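\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dg}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{thm*}{Theorem}
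\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Isotypic diagonal cycles on modular curves]
{A non-vanishing theorem for \\ isotypic diagonal cycles on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a sufficiently large prime and let $\Delta$ be the
Gross-Kudla-Schoen cycle on $X_0(p)^3$. We prove that for every newform $f$ of
level $p$ the $f$-isotypic part of $\Delta$ in the first variable is non-zero
modulo algebraic equivalence. For large squarefree levels prime to $6$ we show
that the Beilinson-Bloch height is positive definite on the translates of
$\Delta$ by endomorphisms of the Jacobian acting in one variable.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=X_0(N)$ be the modular curve of squarefree level $N$, and let $J$ be its
Jacobian. Correcting the small diagonal of $X^3$ by the partial diagonals through
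the cusp $\infty$ gives a homologically trivial $1$-cycle $\Delta$. The Hecke
correspondences act on each factor, and they split $\Delta$ into pieces
$\Delta_{f,f',f''}$ indexed by triples of eigenforms.

This cycle was introduced by Gross, Kudla and Schoen \cite{GK,GS}. The height of
$\Delta_{f,f',f''}$ is conjectured in \cite{GK} to be given by the central
derivative of a triple product $L$-function; see \cite{YZZ} for results on Shimura
curves. Deciding which pieces are non-zero is a separate problem. For some Shimura
curves all of them vanish \cite{QZ}.

More recently Kerr, Li, Qiu and Yang \cite{KLQY} proved that the whole cycle has
infinite order in the Chow group for a large family of modular curves, and Lupoian
and Rawson \cite{LR} did so for all but finitely many $X_0(N)$. Both works contract
two of the factors against a correspondence, which produces a Chow-Heegner point
on $J$ in the sense of \cite{DRS}. In prime level this only detects pieces
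$\Delta_{f,f',f'}$ with a repeated form, and only when the $f$-part of $J(\Q)$ is
infinite. Moreover, those pieces are algebraically trivial. The method therefore
leaves open whether every newform occurs in $\Delta$, and it gives no information
modulo algebraic equivalence. Our main result settles both points in large prime
level.

\begin{thm*}[Theorem \ref{thm:main}]
Let $N=p$ be a sufficiently large prime. For every newform $f$ of weight $2$ and
level $p$ there are newforms $f',f''$ such that $\Delta_{f,f',f''}$ has positive
height and is not algebraically trivial. Consequently, for every non-zero
$T\in\End(J)$ the cycle $(T\otimes1\otimes1)\Delta$ has infinite order modulo
algebraic equivalence.
\end{thm*}

The first half of the proof works for every squarefree $N$ prime to $6$. We show
in Theorem \ref{thm:height} that the height of $(T\otimes1\otimes1)\Delta$ is at
least
\[
  \left(\tfrac13-o(1)\right)\tr(T^\dagger T)\log N,
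\]
uniformly in $T\in\End(J)\otimes\R$. This verifies the Hodge index conjecture of
Beilinson \cite{Bei} on a space of cycles whose dimension is at least the genus.
We start from the formula of Zhang \cite{Zh10}, which writes the height as an
intersection number on $X\times X$. We bound its global part by combining the
Hodge index theorem with the nefness of canonical metrics, an idea used by de Jong
\cite{dJ} and Wilms \cite{Wi} to bound the self-intersection of the dualizing
sheaf. The factor $\log N$ comes from the work of Abbes, Michel and Ullmo
\cite{AU,MU}. The local terms at the bad primes are also of size $\log N$, so we
need to estimate them with explicit constants.

The second half shows that the pieces with a repeated form do not account for this
height. For the pieces $\Delta_{f,f',f'}$ we write the Chow-Heegner points in
terms of Heegner divisors, as in \cite{KLQY}. By Gross, Kohnen and Zagier
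\cite{GKZ} and Borcherds \cite{Bor}, the $f$-components of these divisors are the
coefficients of a single Jacobi form. This gives a mean square estimate with a
power saving.

The argument averages over $f'$ and $f''$, so it does not decide whether a given
triple gives a non-zero class. We have not computed how large the level must be.

\medskip

The plan of the article is the following. After fixing notation, we introduce the
cycles in Section \ref{sect:cycles} and bound their heights in terms of local
integrals in Section \ref{sect:zhang}. The next two sections estimate these
integrals. In Section \ref{sect:chow} we single out the algebraically trivial
pieces, whose size we bound in Section \ref{sect:jacobi}. The main results are
proved in Section \ref{sect:main}, and the last section applies them to modular
parametrizations.

\section{Setting}

Let $N$ be squarefree and prime to $6$, with $\nu$ prime factors. Let
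$X=X_0(N)/\Q$, and assume that its genus $g$ is at least $2$. With
$\psi(N)=\prod_{p\mid N}(p+1)$ we have $g=\psi(N)/12+O(2^\nu)$. Implied constants
depend at most on $\eps>0$, and $o(1)$ denotes a quantity that depends only on $N$
and tends to $0$ as $N\to\infty$.

Let $\iota:X\to J$ be the map $x\mapsto x-\infty$. We write $|x|^2$ for the
N\'eron-Tate height on $J(\ov\Q)\otimes\R$, normalized to be minus the Arakelov
self-intersection. All heights are divided by the degree of the number field used
to compute them.

We denote by $\End(J)$ the ring of endomorphisms defined over $\Q$, by $\dagger$
the Rosati involution, and by $\tr$ the trace on holomorphic differentials. Thus
$\tr1=g$. We call $T\in\End(J)\otimes\R$ \emph{positive} if $T=T^\dagger$ and its
eigenvalues are non-negative.

When $N=p$ is prime, every endomorphism of $J_\C$ lies in the rational Hecke
algebra \cite{Ri}. Then $\End(J)\otimes\R=\bigoplus_f\R e_f$, where $f$ runs over
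the $g$ normalized newforms and the $e_f$ are orthogonal positive idempotents of
trace $1$.

\section{Diagonal cycles}\label{sect:cycles}

We identify $\End(J)\otimes\Q$ with the space of classes in
$\Pic(X\times X)\otimes\Q$ which are trivial on $\infty\times X$ and on
$X\times\infty$. If $\dg$ is the diagonal of $X\times X$, then $1$ corresponds to
$\dg-\infty\times X-X\times\infty$. The intersection number of $S$ and $T$ is
$-2\tr(ST^\dagger)$.

For non-empty $I\subseteq\{1,2,3\}$ let $\Delta_I\subseteq X^3$ be the curve of
points whose coordinates in $I$ agree and whose other coordinates equal $\infty$.
The Gross-Kudla-Schoen cycle is
\[
  \Delta=\sum_I(-1)^{|I|+1}\Delta_I\qquad\in\CH_1(X^3).
\]
It is symmetric, homologically trivial, and fixed by $1\otimes1\otimes1$. For
$S,T,U\in\End(J)\otimes\R$ we let
\[
  \Delta(S,T,U)=(S\otimes T\otimes U)\Delta,\qquad
  H(S,T,U)=\ip{\Delta,\Delta(S,T,U)},
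\]
where $\ip{\cdot,\cdot}$ is the Beilinson-Bloch height pairing. The form $H$ is
trilinear and symmetric.

We only apply this pairing to images under correspondences of $\Delta$ and of
degree zero divisors on curves. For these cycles it is defined unconditionally,
and a correspondence is adjoint to its transpose (see \cite{Bei,GS,Zh10}). On a
curve it is given by $\ip{x,x}=-|x|^2$. In particular,
\begin{equation}\label{eqn:adjoint}
  \ip{\Delta(T,1,1),\Delta(T,1,1)}=H(T^\dagger T,1,1).
\end{equation}

\section{Adelic line bundles and Zhang's formula}\label{sect:zhang}

We use the intersection theory of integrable adelic line bundles \cite{Zh95}. The
Hodge index theorem of Faltings and Hriljac, in its adelic form \cite{YZ}, says
that an integrable $\ov D$ of degree $0$ on $X$ satisfies
\begin{equation}\label{eqn:hodge}
  \ov D{}^2\le-|D|^2 .
\end{equation}
Indeed, $\ov D$ is the orthogonal sum of a flat bundle, whose square is $-|D|^2$,
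and a vertical one, whose square is non-positive.

For each place $v$ of $\Q$ let $\mu_v$ be the admissible probability measure on the
analytic curve $X_v^{\mathrm{an}}$, and let $G_v(x,y)$ be its Green function,
normalized by $\int G_v(x,y)\,d\mu_v(y)=0$ (see \cite{Zh93} and
\cite[Appendix A]{Yu}). Setting $-\log\|1\|_v=G_v$ on $\OO(\dg)$ gives an adelic
line bundle $\ov\dg$ on $X\times X$. Its restriction to $\infty\times X$ is denoted
by $\ov\infty$. Its restriction to $\dg$ is $-\omega_a$, where $\omega_a$ is the
admissible dualizing sheaf.

Let $\ov P$ be the Poincar\'e bundle on $J\times J$ with its canonical metric, with
the sign for which its height function is the N\'eron-Tate pairing. For symmetric
$T\in\End(J)\otimes\Q$ we consider the adelic $\Q$-line bundles
\[
  \ov L_T=(1,T)^*\ov P\ \text{ on }J,\qquad
  \ov P_T=(\iota\times T\iota)^*\ov P\ \text{ on }X\times X,\qquad
  \ov M_T=\iota^*\ov L_T\ \text{ on }X.
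\]
They are linear in $T$. We have $\ov P_T|_\dg=\ov M_T$ and $\deg M_T=2\tr T$. The
\emph{Chow-Heegner point} of $T$ is
\[
  c(T)=M_T-2\tr(T)\,\infty\qquad\in J(\Q)\otimes\Q,
\]
and we extend $c$ linearly to real $T$. If $T$ is positive and invertible then
$L_T$ is symmetric and ample, so $\ov L_T$ and all its pullbacks are nef
\cite{Zh95}.

The Deligne pairing of two flat line bundles of degree zero is the inverse of the
canonically metrized Poincar\'e bundle (see \cite[Section 2]{Yu}). Applying this
to the pairs $(x-\infty,y-\infty)$ and $(x-\infty,T(x-\infty))$ we obtain
\begin{align}
  -\ov P_1&=\ov\dg-p_1^*\ov\infty-p_2^*\ov\infty+(\ov\infty^2),\label{eqn:p1}\\
  \ov P_T\cdot\ov P_1\cdot p_i^*\ov N&=-\ov M_T\cdot\ov N \label{eqn:push}
\end{align}
for every integrable $\ov N$ on $X$. Here $p_1,p_2$ are the projections, and
$(\ov\infty^2)$ is a constant bundle of arithmetic degree $\ov\infty^2$.
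Restricting \eqref{eqn:p1} to $\dg$ gives
\begin{equation}\label{eqn:m1}
  \ov M_1=\omega_a+2\,\ov\infty-(\ov\infty^2),\qquad c_1(\ov M_1)_v=2g\mu_v .
\end{equation}

The bundle $-\ov P_T$ is the admissible extension of the correspondence $T$,
rigidified along $\infty$. The result of Zhang therefore reads as follows.

\begin{thm}\cite[Theorem 2.3.5]{Zh10}\label{thm:zhang}
For symmetric $S,T,U\in\End(J)\otimes\Q$ we have
$H(S,T,U)=-\ov P_S\cdot\ov P_T\cdot\ov P_U$.
\end{thm}

From here until the end of Section \ref{sect:arch} we fix a positive invertible
$T\in\End(J)\otimes\Q$, and we put
\[
  t=\tr T,\qquad
  I_v=\int_{(X\times X)_v^{\mathrm{an}}}G_v\,c_1(\ov P_T)\,c_1(\ov P_1).
\]

\begin{prop}\label{prop:global}
We have
\[
  H(T,1,1)\ge\frac{t\,\omega_a^2}{2g-2}+\frac{|c(T)|^2}{t}+\sum_vI_v .
\]
\end{prop}

\begin{proof}
The induction formula \cite{CT}, applied to the section $1$ of $\OO(\dg)$, gives
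$\ov P_T\cdot\ov P_1\cdot\ov\dg=\ov M_T\cdot\ov M_1+\sum_vI_v$. On the generic fibre
$P_T\cdot P_1=-2t$. Hence Theorem \ref{thm:zhang} together with \eqref{eqn:p1},
\eqref{eqn:push} and \eqref{eqn:m1} gives
\begin{align*}
  H(T,1,1)
  &=\ov M_T\cdot\ov M_1+2\,\ov M_T\cdot\ov\infty-2t\,\ov\infty^2+\sum_vI_v\\
  &=\ov M_T\cdot\omega_a
    +4\left(\ov M_T\cdot\ov\infty-t\,\ov\infty^2\right)+\sum_vI_v .
\end{align*}
Since $\ov M_T$ is nef, $\ov M{}_T^2\ge0$. Applying \eqref{eqn:hodge} to
$\ov M_T-\frac{t}{g-1}\omega_a$ and to $\ov M_T-2t\,\ov\infty$ we get, respectively,
\[
  \ov M_T\cdot\omega_a\ge\frac{t\,\omega_a^2}{2g-2},\qquad
  4t\left(\ov M_T\cdot\ov\infty-t\,\ov\infty^2\right)\ge|c(T)|^2 . \qedhere
\]
\end{proof}

\section{The finite places}\label{sect:finite}

The following lemma reduces the estimate of $I_p$ to a lower bound for $G_p$.

\begin{lemma}\label{lem:domination}
Let $p$ be a prime, and let $a\ge0$ be a continuous function on
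$X_p^{\mathrm{an}}$ such that $G_p(x,y)+a(x)+a(y)\ge0$. Then
\[
  I_p\ge-2gt\left(\max a+\int a\,d\mu_p\right).
\]
\end{lemma}

\begin{proof}
Let $\ov A_T=p_1^*\ov M_T+p_2^*\ov M_T$. The bundles $\ov A_T\pm2\ov P_T$ are the
pullbacks of $\ov L_T$ under $(x,y)\mapsto\iota x\pm\iota y$, so they are nef. The
same holds with $1$ in place of $T$. Thus
$c_1(\ov A_T\pm2\ov P_T)\,c_1(\ov A_1\pm2\ov P_1)$ is a positive measure when the
two signs agree. Adding these two measures we find that
\[
  \sigma:=c_1(\ov P_T)\,c_1(\ov P_1)\ge-\tau,\qquad
  \tau:=\tfrac14\,c_1(\ov A_T)\,c_1(\ov A_1).
\]
Terms pulled back twice from the same factor vanish. Writing $m=c_1(\ov M_T)_p$,
which is a positive measure of mass $2t$, we see from \eqref{eqn:m1} that
$\tau=\frac g2(m\times\mu_p+\mu_p\times m)$. By Fubini's theorem and the
normalization of $G_p$ we have $\int G_p\,d\tau=0$.

Taking $\ov N$ vertical in \eqref{eqn:push} shows that $p_{i*}\sigma=-m$. Put
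$G'=G_p+p_1^*a+p_2^*a\ge0$. Then
\[
  I_p=\int G'\,d\sigma+2\int a\,dm\ \ge\ -\int G'\,d\tau
     =-g\int a\,dm-2gt\int a\,d\mu_p,
\]
and the claim follows.
\end{proof}

If $p\nmid N$ then $G_p\ge0$, so $I_p\ge0$.

Now let $p\mid N$. By \cite{DR}, the curve $X$ has a semistable model whose
geometric fibre at $p$ consists of two copies of $X_0(N/p)$ crossing at the
supersingular points. Its reduction graph has two vertices, joined by one edge for
each supersingular point. The length $\ell_i\in\{1,2,3\}$ of the $i$-th edge is
half the number of automorphisms of that point. There are at most $g+1$ edges, and
at most $2^\nu$ of them have $\ell_i>1$. By the mass formula,
\begin{equation}\label{eqn:mass}
  n:=\sum_i\frac1{\ell_i}=\frac{(p-1)\psi(N/p)}{12}
   =\frac{p-1}{p+1}\,g\,(1+o(1)).
\end{equation}

We denote by $(i,s)$, with $s\in[0,1]$, the point of the $i$-th edge at distance
$\ell_is$ from the first vertex. The effective resistance between $x=(i,s)$ and
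$y=(j,s')$ is
\begin{equation}\label{eqn:resistance}
  r(x,y)=\ell_is(1-s)+\ell_js'(1-s')+\frac{(s-s')^2}{n}
        -2\delta_{ij}\ell_i\left(\min(s,s')-ss'\right).
\end{equation}

We recall the following facts from \cite{Zh93}. The measure $\mu_p$ is supported
on the graph. It is uniform on the $i$-th open edge, with mass $m_i\le1/g$, and in
our case it is invariant under $s\mapsto1-s$. The Green function $g_\mu$ of the
graph differs from $-r/2$ by the sum of a function of $x$ and a function of $y$,
and its integral against $\mu_p$ in either variable is $0$. Finally,
$G_p\ge g_\mu\log p$, where functions on the graph are extended to
$X_p^{\mathrm{an}}$ by the retraction.

\begin{prop}\label{prop:finite}
We have $\sum_pI_p\ge-(1+o(1))\,t\log N$.
\end{prop}

\begin{proof}
Let $p\mid N$. By \eqref{eqn:resistance}, up to functions of one variable $-r/2$
equals
\[
  k(x,y)=\delta_{ij}\ell_i\left(\min(s,s')-ss'\right)
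        +\frac{(s-\frac12)(s'-\frac12)}{n}.
\]
By the symmetry of $\mu_p$ we have
$b(x):=\int k(x,y)\,d\mu_p(y)=m_i\ell_is(1-s)/2$. Hence
\[
  g_\mu(x,y)=k(x,y)-b(x)-b(y)+\int b\,d\mu_p\ \ge\ -a_0(x)-a_0(y),
\]
where
\[
  a_0(x)=\frac{\ell_is(1-s)}{2g}+\frac{(s-\frac12)^2}{2n}
  \le\frac{\ell_i}{8\min(g,n)} .
\]
The function $a_0$ is continuous and Galois invariant, so Lemma
\ref{lem:domination} applies to $a=a_0\log p$. We have $\ell_i\le3$, and the open
edges with $\ell_i>1$ have total measure at most $2^\nu/g$. Using \eqref{eqn:mass}
we obtain
\[
  I_p\ge-2gt\,\frac{3+1+2^{\nu+1}/g}{8\min(g,n)}\log p
     \ge-(1+o(1))\,t\,\frac{p+1}{p-1}\log p .
\]
To conclude, note that $\sum_{p\mid N}\frac{\log p}{p-1}=o(\log N)$.
\end{proof}

The same graph controls the main term. The following is a consequence of
\cite{AU,MU}.

\begin{prop}\label{prop:omega}
We have $\omega_a^2\ge\left(\frac83-o(1)\right)g\log N$.
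\end{prop}

\begin{proof}
By \cite{MU}, the Arakelov dualizing sheaf of the minimal regular model satisfies
$\omega_{\mathrm{Ar}}^2=(3+o(1))\,g\log N$. By \cite{Zh93,Zh10},
\[
  \omega_a^2=\omega_{\mathrm{Ar}}^2-\sum_{p\mid N}\epsilon_p\log p,\qquad
  \epsilon_p=\iint r(x,y)\,\delta_K(x)\,d\mu_p(y),
\]
where the canonical divisor $K$ of the graph has multiplicity $g-1$ at each of the
two vertices. If $x$ is a vertex, \eqref{eqn:resistance} gives
$r(x,y)\le\ell_js'(1-s')+1/n$. Therefore
\[
  \epsilon_p\le(2g-2)\Big(\frac1{6g}\sum_j\ell_j+\frac1n\Big)
  \le\left(\tfrac13+o(1)\right)g,
\]
because $\sum_j\ell_j\le g+1+2^{\nu+1}$.
\end{proof}

\section{The archimedean place}\label{sect:arch}

Write $z=x+iy$ and $dA=dx\,dy/y^2$. For a cuspform $F$ of weight $2$ let
$\|F\|^2=\int_{\Gamma_0(N)\backslash\HH}|F|^2\,dx\,dy$. Let $F_1,\dots,F_g$ be an
orthonormal basis of eigenvectors of $T$, with eigenvalues $t_1,\dots,t_g$, and put
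$B=y^2\sum_j|F_j|^2$. Then $\mu_\infty=B\,dA/g$. The next bound is known (see
\cite{JK}), and we include a short proof.

\begin{lemma}\label{lem:bergman}
We have $B\ll1$.
\end{lemma}

\begin{proof}
The value $B(z)$ is the maximum of $y^2|F(z)|^2$ over the forms with $\|F\|=1$.
Replacing $\Gamma_0(N)$ by a conjugate $\Gamma\subseteq\SL_2(\Z)$, we may assume
that $y\ge\sqrt3/2$. Let $h$ be the width of $\infty$ for $\Gamma$. If $y\le h$,
the Euclidean disc of radius $y/2$ about $z$ maps to $\Gamma\backslash\HH$ with
fibres of absolutely bounded size, and the mean value inequality gives
$y^2|F(z)|^2\ll1$. If $y>h$, the maximum principle for $F(z)e^{-2\pi iz/h}$ gives
\[
  y|F(z)|\le\frac yh\,e^{-2\pi(y/h-1)}\max_{\im z'=h}h|F(z')|\ll1 . \qedhere
\]
\end{proof}

\begin{prop}\label{prop:arch}
We have $|I_\infty|\ll t$.
\end{prop}

\begin{proof}
The curvature of $\ov P_T$ at a point $(z,z')$ is
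\[
  \frac i2\sum_jt_j\left(F_j(z)\ov{F_j(z')}\,dz\wedge d\bar z'
  +F_j(z')\ov{F_j(z)}\,dz'\wedge d\bar z\right).
\]
Let $R_{jk}=y^2F_j\ov{F_k}-\delta_{jk}B/g$, a function of mean zero. Multiplying
the two curvature forms and using the normalization of $G_\infty$ we get
\[
  I_\infty=-2\sum_{j,k}t_jE_{jk},\qquad
  E_{jk}=\iint G_\infty(z,z')R_{jk}(z)\ov{R_{jk}(z')}\,dA\,dA' .
\]
The function $u(z)=\int G_\infty(z,z')R_{jk}(z')\,dA'$ is smooth on $X(\C)$, and
\[
  E_{jk}=\int\bar u\,R_{jk}\,dA=\frac1{2\pi}\int|\nabla u|^2\,dA .
\]
By Selberg's theorem \cite{Se}, the $L^2$-distance from $u$ to the constants is at
most $(16/3)^{1/2}\|\nabla u\|_2$. The Cauchy-Schwarz inequality then gives
$0\le E_{jk}\ll\int|R_{jk}|^2dA$. Finally, by Lemma \ref{lem:bergman},
\[
  \sum_k\int|R_{jk}|^2dA
  \le2\int y^2|F_j|^2B\,dA+\frac2{g^2}\int B^2\,dA\ll1 . \qedhere
\]
\end{proof}

\section{Chow-Heegner points and algebraic equivalence}\label{sect:chow}

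In this section and the next one $N=p$ is prime. We abbreviate
\[
  \Delta_{f,f',f''}=\Delta(e_f,e_{f'},e_{f''}),\qquad
  H_{f,f',f''}=H(e_f,e_{f'},e_{f''}),\qquad c_f=c(e_f).
\]
Since the $e_f$ are symmetric idempotents, $H_{f,f',f''}$ is the height of
$\Delta_{f,f',f''}$. We denote by $\Griff$ the group of homologically trivial
$1$-cycles on $X^3_{\ov\Q}$ modulo algebraic equivalence.

The pieces with a repeated form come from points of $J$; compare \cite{GK,DRS}.

\begin{prop}\label{prop:repeated}
For any two newforms $f,f'$ we have
\[
  \Delta_{f',f',f}=\tfrac12\,e_{f'}\times e_fc_{f'},\qquad
  H_{f',f',f}=\tfrac12\,|e_fc_{f'}|^2 ,
\]
where in the first formula $e_{f'}$ is regarded as a divisor class on $X\times X$.
In particular, $\Delta_{f',f',f}$ vanishes in $\Griff\otimes\R$.
\end{prop}

\begin{proof}
Let $\mathfrak h=(X,e_{f'})$, a Chow motive with real coefficients. Its cohomology
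has dimension $2$ and lies in degree $1$. Hence the part of
$\mathfrak h\otimes\mathfrak h$ fixed by the exchange of the two factors of
$X\times X$ has one-dimensional cohomology. The symmetric divisor class $e_{f'}$
lies in that part and has self-intersection $-2$, so it splits off a Lefschetz
motive. The complement is finite dimensional in the sense of Kimura and has no
cohomology, so it is zero \cite{Ki}.

The cycle $\Delta_{f',f',f}$ is symmetric in its first two variables. It is
therefore equal to $e_{f'}\times x$ for some $x\in e_f(J(\Q)\otimes\R)$. We now
intersect with $p_{12}^*e_{f'}$ and push forward to the third factor. This
operation sends $e_{f'}\times x$ to $-2x$. It sends $\Delta$ to
$e_{f'}|_\dg+2\infty=-c_{f'}$, and hence $\Delta_{f',f',f}$ to $-e_fc_{f'}$. This
proves the first formula. By adjunction, the height of $e_{f'}\times x$ is
$(-2)(-|x|^2)$, which proves the second.
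\end{proof}

For the other pieces we use the classical obstruction coming from sub-Hodge
structures, in the spirit of Griffiths and of Bloch \cite{Bl}.

\begin{prop}\label{prop:distinct}
Let $f,f',f''$ be distinct. If $\Delta_{f,f',f''}$ vanishes in $\Griff\otimes\R$,
then $H_{f,f',f''}=0$.
\end{prop}

\begin{proof}
Let $V_f=e_fH^1(X,\C)$. The commutant of the Hodge group of $J$ is
$\bigoplus_f\C e_f$, so the $V_f$ are pairwise non-isomorphic irreducible
symplectic representations of dimension $2$ of this connected reductive group. By
Goursat's lemma, its complexification is $\prod_f\SL(V_f)$. Hence
$V=V_f\otimes V_{f'}\otimes V_{f''}$ is irreducible. It contains a non-zero class
of type $(3,0)$.

Let $E=e_f\otimes e_{f'}\otimes e_{f''}$. Let $C$ be a smooth projective curve over
$\ov\Q$ and let $\Gamma\in\CH^2(C\times X^3)$. The image of
$(1\otimes1\otimes1)\Gamma_*$ on $H^1(C,\Q)$ is a rational sub-Hodge structure of
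$H^1(X,\Q)^{\otimes3}$ with no part of type $(3,0)$. So $E\Gamma_*H^1(C,\C)$ is a
proper subrepresentation of $V$, and therefore it is zero.

By hypothesis, $\Delta_{f,f',f''}=\sum_iE\Gamma_{i*}x_i$ for some such pairs
$(C_i,\Gamma_i)$ and some real divisors $x_i$ of degree zero on $C_i$. Then
\[
  H_{f,f',f''}=\sum_{i,j}\ip{x_j,\Gamma_j^*E\Gamma_{i*}x_i}.
\]
The element of $\Hom(\Jac C_i,\Jac C_j)\otimes\R$ given by $\Gamma_j^*E\Gamma_{i*}$
acts as zero on $H^1$, so it is zero. Hence every term vanishes.
\end{proof}

\section{Heegner divisors and Jacobi forms}\label{sect:jacobi}

Our goal in this section is to bound $\sum_{f'}|e_fc_{f'}|^2$ for a fixed newform
$f$. Let $w$ be the Fricke involution. The difference of the two cusps is torsion,
and $w$ commutes with $e_{f'}$, so every $c_{f'}$ is fixed by $w$. The sum
therefore vanishes unless $f|w=f$, which we assume from now on.

For $D<0$ and $r\in\Z/2p$ with $r^2\equiv D\pmod{4p}$, let $Z(D,r)$ be the Heegner
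divisor of \cite{GKZ}. It is the sum of the roots of the positive definite forms
$[pa,b,c]$ of discriminant $D$ with $b\equiv r\pmod{2p}$, taken modulo
$\Gamma_0(p)$ and weighted by the inverse order of their stabilizers in
$\Gamma_0(p)/\{\pm1\}$. We let $y(D,r)$ be the class of
$Z(D,r)-\deg Z(D,r)\,\infty$, and for $d>0$ we put
\[
  z(d)=\sum_r|e_f\,y(-d,r)|^2 .
\]
This sum has at most two terms.

\begin{thm}[Gross-Kohnen-Zagier, Borcherds]\label{thm:gkz}
Let $\phi=\sum_{n,r}C(r^2-4pn,r)q^n\zeta^r$ be a non-zero Jacobi cuspform of weight
$2$ and index $p$, with real coefficients, corresponding to $f$. There exists
$y_f\in J(\Q)\otimes\R$ such that, for all $D$ and $r$,
\[
  e_f\,y(D,r)=C(D,r)\,y_f,\qquad |y_f|^2=\kappa\,\frac{L'(f,1)}{\|\phi\|^2},
\]
where $\kappa>0$ is an absolute constant.
\end{thm}

For $D$ prime to $2p$ this is \cite[Theorem C]{GKZ}. By \cite[Example 5.1]{Bor},
the generating series of all the $e_f\,y(D,r)$ is a Jacobi form. It has the Hecke
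eigenvalues of $f$ by \cite[p.~507]{GKZ}, so it is a multiple of $\phi$ by
multiplicity one \cite{SZ}. This gives the statement for every $D$.

\begin{lemma}\label{lem:meansquare}
For $Y\ge p$ we have $\sum_{d\le Y}z(d)\ll(Y/p)^{3/2}\,p^{3/4+\eps}$.
\end{lemma}

\begin{proof}
Let $h_r(\tau)=\sum_DC(D,r)q^{|D|/4p}$, where $\tau=u+iv$. The function
$\Phi=v^{3/2}\sum_r|h_r|^2$ is invariant under $\SL_2(\Z)$, and by
\cite[Theorem 5.3]{EZ} its integral over a fundamental domain is
$O(\sqrt p\,\|\phi\|^2)$. Parseval's identity gives
\[
  \sum_dz(d)\,e^{-\pi dv/p}=|y_f|^2\,v^{-3/2}\int_0^1\Phi(u+iv)\,du .
\]
We average this over $v\in[v_0/2,v_0]$, where $v_0=p/Y\le1$. The resulting
rectangle meets each $\SL_2(\Z)$-orbit in $O(1/v_0)$ points. Hence
\[
  \sum_{d\le Y}z(d)\ll v_0^{-3/2}\sqrt p\,|y_f|^2\|\phi\|^2
  \ll(Y/p)^{3/2}\sqrt p\;L'(f,1).
\]
The claim follows from the convexity bound $L'(f,1)\ll p^{1/4+\eps}$.
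\end{proof}

The next lemma is the fixed point computation behind the Eichler-Selberg trace
formula; see also \cite{KLQY}.

\begin{lemma}\label{lem:fixed}\leavevmode
\begin{enumerate}
\item For every $n\ge1$, the point $c(T_n)$ is a linear combination, with
absolutely bounded coefficients, of the points $y(s^2-4n,r)$ with $s^2<4n$.
\item For $n<p/4$, the point $c(wT_n)$ is an absolutely bounded multiple of
$y(-4pn,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
These correspondences preserve the cusps, and cuspidal divisors of degree zero are
torsion. So, up to sign and cuspidal terms, we must compute their restrictions to
the diagonal. We do this on the moduli stack of pairs $(E,C)$, where $C$ is a
subgroup of order $p$ of the elliptic curve $E$.

A non-cuspidal fixed point of $T_n$ is given by an endomorphism $\alpha$ of $E$ of
degree $n$ with $\alpha(C)=C$. If $n$ is a square prime to $p$, the scalars
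$\alpha=\pm\sqrt n$ give the diagonal itself. Its self-intersection is minus the
canonical class of the stack, which is cuspidal. Any other $\alpha$ acts on the
tangent line by $(\alpha/\bar\alpha)^{\pm1}\ne1$, so it gives a transversal
intersection. The triples $(E,C,\alpha)$ in which $\alpha$ has trace $s$ and
stabilizes $C$ are parametrized, up to conjugating $\alpha$, by the divisors
$Z(s^2-4n,r)$. There $\alpha$ acts on $C$ by $(s\pm r)/2$, so the condition
$\alpha(C)=C$ depends only on $s$ and $\pm r$. This proves (1).

A non-cuspidal fixed point of $wT_n$ is given by an endomorphism $\alpha$ of degree
$pn$ with $\alpha(E[p])=C$ and $\alpha(C)=0$. Its trace $s$ is divisible by $p$.
Since $s^2\le4pn<p^2$, we have $s=0$, and (2) follows in the same way.
\end{proof}

We also need to control a cuspform by its first $O(p)$ coefficients.

\begin{lemma}\label{lem:petersson}
Let $F=\sum_na_nq^n$ be a cuspform of weight $2$ for $\Gamma_0(p)$. Then
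\[
  \|F\|^2\le\sum_n\frac{|a_n|^2}{4\pi n}\,e^{-3\pi n/p}
           +\sum_n\frac{|a_{pn}|^2}{4\pi n}\,e^{-4\pi n}.
\]
\end{lemma}

\begin{proof}
Since $F|w=-\sum_na_{pn}q^n$, by Parseval's identity it suffices to show the
following: for every $z\in\HH$ there exists $\gamma\in\Gamma_0(p)$ with
$\im\gamma z\ge3/(4p)$ or $\im w\gamma z\ge1$.

Consider the form $Q(c,d)=|cz+d|^2/\im z$ on the lattice of pairs with $p\mid c$.
This lattice has a basis $u_1,u_2$ with $Q(u_1)\le Q(u_2)$ and
$Q(u_1)Q(u_2)\le4p^2/3$. If the second coordinate of $u_i$ is prime to $p$, then
$u_i$ is the bottom row of some $\gamma$, and $\im\gamma z=1/Q(u_i)$. Otherwise it
is the bottom row of some $w\gamma$, and $\im w\gamma z=p/Q(u_i)$. We are done
using $u_1$, unless it is of the second kind and $Q(u_1)>p$. In that case $u_2$ is
of the first kind, and $Q(u_2)<4p/3$.
\end{proof}

\begin{prop}\label{prop:small}
For every newform $f$ of level $p$ we have
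\[
  \sum_{f'}|e_fc_{f'}|^2\ll p^{-1/4+\eps}.
\]
\end{prop}

\begin{proof}
Consider the cuspform $F=\sum_{f'}e_fc_{f'}\otimes f'$, with values in the
Euclidean space $J(\Q)\otimes\R$. By linearity, its $n$-th coefficient is
$a_n=e_f\,c(T_n)$. Since $\|f'\|^2\gg p^{1-\eps}$ by \cite{HL}, it suffices to
prove that $\|F\|^2\ll p^{3/4+\eps}$. We apply Lemma \ref{lem:petersson} to each
coordinate of $F$.

By part (1) of Lemma \ref{lem:fixed} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eqn:an}
  |a_n|^2\ll\sqrt n\sum_{s^2<4n}z(4n-s^2).
\end{equation}
Using Lemma \ref{lem:meansquare}, we see that the first sum in Lemma
\ref{lem:petersson} is
\[
  \ll\sum_dz(d)\,e^{-d/p}\sum_{s\in\Z}\frac{e^{-s^2/p}}{\sqrt{d+s^2}}
  \ll p^{3/4+\eps}\log p .
\]

For the second sum, note that $T_{pn}=-wT_n$ on $J$. If $n<p/4$, part (2) of Lemma
\ref{lem:fixed} gives $|a_{pn}|^2\ll z(4pn)\ll n^{3/2}p^{3/4+\eps}$. If $n\ge p/4$,
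then \eqref{eqn:an} gives $|a_{pn}|^2\ll n^{5/2}p^{3/4+\eps}$. Hence the second sum
is $O(p^{3/4+\eps})$ as well.
\end{proof}

\section{Main results}\label{sect:main}

We first return to an arbitrary squarefree level $N$ prime to $6$.

\begin{thm}\label{thm:height}
For every non-zero positive $T\in\End(J)\otimes\R$ we have
\begin{equation}\label{eqn:lower}
  H(T,1,1)\ge\left(\tfrac13-o(1)\right)\tr(T)\log N+\frac{|c(T)|^2}{\tr T}.
\end{equation}
In particular, for every $T\in\End(J)\otimes\R$,
\[
  \ip{\Delta(T,1,1),\Delta(T,1,1)}
  \ge\left(\tfrac13-o(1)\right)\tr(T^\dagger T)\log N .
\]
Thus for large $N$ the map $T\mapsto\Delta(T,1,1)$ embeds $\End(J)\otimes\R$ in
$\CH_1(X^3)\otimes\R$, and the height is positive definite on its image.
\end{thm}

\begin{proof}
Suppose first that $T$ is rational and invertible. We insert Propositions
\ref{prop:omega}, \ref{prop:finite} and \ref{prop:arch} into Proposition
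\ref{prop:global}. The coefficient of $\tr T$ is at least
\[
  \left(\tfrac43-o(1)\right)\log N-(1+o(1))\log N-O(1),
\]
which gives \eqref{eqn:lower}. These $T$ are dense among the positive elements of
$\End(J)\otimes\R$, and the error terms do not depend on $T$. So \eqref{eqn:lower}
holds in general by continuity. The other statements follow from
\eqref{eqn:adjoint}.
\end{proof}

We can now prove the result stated in the introduction.

\begin{thm}\label{thm:main}
Let $N=p$ be prime. For every newform $f$ of level $p$ we have
\begin{equation}\label{eqn:main}
  \sum_{\substack{f',f''\\ f,f',f''\ \mathrm{distinct}}}H_{f,f',f''}
  \ge\left(\tfrac13-o(1)\right)\log p .
\end{equation}
Hence, if $p$ is sufficiently large, the following holds.
\begin{enumerate}
\item For every $f$ there exist $f',f''$ such that $\Delta_{f,f',f''}$ has positive
height and is non-zero in $\Griff\otimes\R$.
\item For every non-zero $T\in\End(J)$, the class of $\Delta(T,1,1)$ in $\Griff$
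has infinite order.
\end{enumerate}
\end{thm}

\begin{proof}
The sum of $H_{f,f',f''}$ over all pairs $(f',f'')$ is $H(e_f,1,1)$. By
\eqref{eqn:lower}, it is at least
\[
  \left(\tfrac13-o(1)\right)\log p+|c_f|^2 .
\]
We remove the terms with a repeated form, which are non-negative by Proposition
\ref{prop:repeated}. Those with $f'=f$ add up to
$\frac12\sum_{f''}|e_{f''}c_f|^2=\frac12|c_f|^2$, and so do those with $f''=f$.
Those with $f'=f''$ add up to $\frac12\sum_{f'}|e_fc_{f'}|^2$, which is
$O(p^{-1/4+\eps})$ by Proposition \ref{prop:small}. This proves \eqref{eqn:main}.

For large $p$ some term of \eqref{eqn:main} is positive, and then (1) follows from
Proposition \ref{prop:distinct}. Given $T\ne0$, choose $f$ with $Te_f=\lambda e_f$
and $\lambda\ne0$, and choose $f',f''$ as in (1). The correspondence
$e_f\otimes e_{f'}\otimes e_{f''}$ acts on $\Griff\otimes\R$ and sends
$\Delta(T,1,1)$ to $\lambda\Delta_{f,f',f''}\ne0$, which proves (2).
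\end{proof}

\begin{remark}
Under the conjecture of Gross and Kudla, \eqref{eqn:main} is a lower bound for a
weighted first moment of the derivatives $L'(f\otimes f'\otimes f'',2)$ with $f$
fixed. Our proof does not use that conjecture.
\end{remark}

\section{Modular parametrizations}

Let $\pi:X\to Y$ be a non-constant morphism over $\Q$ to a smooth projective curve
of positive genus. The main example is a modular parametrization of an elliptic
curve of conductor $N$. No hypothesis on its rank is needed.

\begin{prop}
If $N$ is larger than an absolute constant, the cycle
$(\pi\times\mathrm{id}\times\mathrm{id})_*\Delta$ has infinite order in
$\CH_1(Y\times X\times X)$. If moreover $N$ is prime, it has infinite order modulo
algebraic equivalence.
\end{prop}

\begin{proof}
The endomorphism $T=\pi^*\pi_*$ of $J$ is non-zero. Pulling the cycle back to $X^3$
and applying the projector $1\otimes1\otimes1$ gives $\Delta(T,1,1)$. The claims
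now follow from Theorems \ref{thm:height} and \ref{thm:main}.
\end{proof}

\end{document}
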